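\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title[Isospectral degrees on hyperbolic manifolds]
{Isospectral degrees on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\newcommand\Oo{\mathcal O}
\newcommand\Pp{\mathcal P}
\newcommand\Ii{\mathcal I}
\newcommand\Kk{\mathcal K}
\newcommand\cc{\mathfrak c}
\newcommand\zz{\mathbf z}
\newcommand\one{\mathbf 1}
\newcommand\SO{\mathrm{SO}}
\newcommand\vol{\mathrm{vol}}

\begin{document}

\begin{abstract}
We determine, for every $n\geq4$, the sets of degrees $p$ in which two closed connected orientable hyperbolic
$n$-manifolds can be isospectral on $p$-forms. They are the symmetric subsets of $\{0,\dots,n\}$
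whose complement has no isolated element.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be two hyperbolic $n$-manifolds, which we always take to be closed, connected and orientable.
They are called $p$-isospectral when their Hodge Laplacians on $p$-forms have the same eigenvalues, with the same
multiplicities. Let $I(M,M')\subseteq\{0,\dots,n\}$ be the set of all such $p$.
We call it the set of isospectral degrees of the pair. The Hodge star shows that it is symmetric,
i.e., invariant under $p\mapsto n-p$.

For general Riemannian manifolds, the spectrum in one degree does not determine the spectrum in another.
This was shown by C. Gordon for nilmanifolds \cite{gordon}, by A. Ikeda for lens spaces \cite{ikeda}, and by
R. Miatello and J. P. Rossetti for flat manifolds \cite{mr}. The problem of deciding which sets of degrees occur
is stated in \cite[Remark 5.10]{mr}. For spherical space forms there is a restriction, found by E. Lauret, Miatello and
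Rossetti \cite[Corollary 1.2]{lmr}:
\begin{quote}
\textit{Spherical space forms that are isospectral in the degrees $p-1$ and $p+1$ are isospectral in degree $p$.}
\end{quote}
The hyperbolic case has been harder, since the usual forms of the methods of
M.-F. Vign\'eras \cite{vigneras} and T. Sunada \cite{sunada} give pairs that are isospectral in every degree.
The existence of hyperbolic pairs that are isospectral only in some degrees was predicted in \cite[\S1]{lmr}, and
it is asked in \cite[Question 8.10]{lali}. The closest result that we know is due to A. Bartel and A. Page
\cite[\S1.1]{bp}:
\begin{quote}
\textit{Two arithmetic hyperbolic $3$-orbifolds can be isospectral on functions without being isospectral on $1$-forms.}
\end{quote}
Here we solve the problem for hyperbolic manifolds of any dimension $n\geq4$. We say that an element $p$ of a set
of integers is isolated if the set contains neither $p-1$ nor $p+1$.

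\begin{theorem}\label{main}
Let $n\geq4$, and let $I\subseteq\{0,\dots,n\}$. The following conditions are equivalent:
\begin{enumerate}
\item $I=I(M,M')$ for two hyperbolic $n$-manifolds $M$ and $M'$.
\item $I$ is symmetric, and $\{0,\dots,n\}\smallsetminus I$ has no isolated element.
\end{enumerate}
When they hold, $M$ and $M'$ can be chosen arithmetic, commensurable, and of the same volume.
\end{theorem}

For instance, two hyperbolic manifolds can be isospectral in all degrees from $2$ to $n-2$, but not on functions.
On the other hand, the spectrum on $1$-forms always determines the spectrum on functions,
which is false for flat manifolds \cite{lmr}. The implication $(1)\Rightarrow(2)$ is a short consequence of the
trace formula, and it also holds for $n=3$. Our construction for the converse needs $n\geq4$.
It gives a more precise statement, Theorem \ref{tech}, which we postpone to the next section.

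The manifolds are congruence quotients for an orthogonal group over $\Q(\sqrt3)$. We compare their closed geodesics by
counting lattices that are stable under a given isometry. The two counts agree unless a reciprocity law obstructs
it, and we arrange that this happens only for a prescribed finite set of holonomies. This kind of obstruction is
known as selectivity in the theory of orders \cite{cf}, and as endoscopy in the work of J.-P. Labesse and
R. Langlands \cite{ll}. Its role in isospectrality was pointed out by C. Rajan \cite{rajan}, and it also
underlies the examples in \cite{bp}. By itself, this mechanism gives a relation among many congruence quotients,
and therefore disconnected examples. In \S\ref{sieves} we add conditions at auxiliary places that turn
the relation into a comparison between just two torsion-free groups.

\section{Geodesics, holonomies and polynomials}

Throughout, we write $n-1=2k+\delta$ with $\delta\in\{0,1\}$. An oriented closed geodesic $\gamma$ in $M$,
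not necessarily primitive, has a length $\ell(\gamma)$, a multiplicity $\mu(\gamma)$, and a holonomy
$m_\gamma\in\SO(n-1)$. For $\ell>0$ we set
$$S_q(M,\ell)=\sum_{\ell(\gamma)=\ell}\frac{\mathrm{tr}\,\Lambda^q(m_\gamma)}{\mu(\gamma)\det(1-e^{-\ell}m_\gamma)}.$$
Note that $S_q=S_{n-1-q}$ and $S_{-1}=S_n=0$. We write $S_q(M)$ for the function $\ell\mapsto S_q(M,\ell)$.

\begin{proposition}\label{trace}
Two hyperbolic $n$-manifolds are $p$-isospectral if and only if they have the same volume, the same function
$S_{p-1}$, and the same function $S_p$.
\end{proposition}

\begin{proof}
Set $\rho=(n-1)/2$. Selberg's trace formula for the heat kernel on $p$-forms
(see \cite{wallach}, \cite{fried}, \cite{schuster}) states that
\begin{multline*}
\mathrm{Tr}\,e^{-s\Delta_p}=\vol(M)a_p(s)\\
+\sum_{\ell>0}\frac{\ell\, e^{-\rho\ell-\ell^2/4s}}{\sqrt{4\pi s}}
\Big(S_p(M,\ell)e^{-s(\rho-p)^2}+S_{p-1}(M,\ell)e^{-s(\rho-p+1)^2}\Big),
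\end{multline*}
where $a_p$ does not depend on $M$, and it grows as $s^{-n/2}$ when $s\to0$. This proves the sufficiency.
Conversely, assume that the two traces coincide. The series tends to $0$ with $s$, so the volumes agree.
Suppose that $\ell$ is the least length for which the differences $x$ of $S_p$ and $y$ of $S_{p-1}$ are not both zero.
As the number of geodesics grows at most exponentially, we get
$xe^{-s(\rho-p)^2}+ye^{-s(\rho-p+1)^2}=O(e^{-c/s})$ as $s\to0$, for some $c>0$. If $p\neq n/2$, the two exponents differ,
whence $x=y=0$. If $p=n/2$, we have both $x+y=0$ and $x=y$. Either case is a contradiction.
\end{proof}

The next result says that there is no further relation.

\begin{theorem}\label{tech}
Let $n\geq4$, and let $J$ be a proper subset of $\{0,\dots,k\}$. There are two commensurable arithmetic
hyperbolic $n$-manifolds $M$ and $M'$, of the same volume, such that for $0\leq q\leq k$ we have
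$S_q(M)=S_q(M')$ if and only if $q\in J$.
\end{theorem}

We begin by choosing the holonomies. Let $F=\Q(\sqrt3)\subseteq\mathbb R$, let $\Oo=\Z[\sqrt3]$, and let $x\mapsto x^*$
be the non-trivial automorphism of $F$, which also acts on the coefficients of polynomials. We write $\mu_d$ for the
group of $d$-th roots of unity. The ring $\Oo_K=\Z[\mu_{12}]$ is a binary $\Oo$-lattice, with the norm form
$x^2+\sqrt3xy+y^2$. Set
$$L_2=\Oo_K^{\,k}\perp\langle1\rangle^\delta.$$
For a polynomial $P$ of degree $d$, let $\hat P(x)=x^dP(x+x^{-1})$. We call a monic polynomial $P\in\Oo[X]$ of degree $k$
admissible if the roots of $\hat P$ are pairwise distinct roots of unity. None of them is then $\pm1$.
The odd order of $P$ is the odd part of the least common multiple of their orders.

Let $\chi_q(P)$ be the coefficient of $x^q$ in $(1-x)^\delta x^kP(x+x^{-1})$. It is linear in $P$. If $m\in\SO(n-1)$ has
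characteristic polynomial $(x-1)^\delta\hat P$, and $t=e^\ell+e^{-\ell}$, then
\begin{equation}\label{weights}
\frac{\mathrm{tr}\,\Lambda^q(m)}{\det(1-e^{-\ell}m)}=
\frac{(-1)^qe^{k\ell}}{(1-e^{-\ell})^\delta}\cdot\frac{\chi_q(P)}{P(t)}.
\end{equation}
Define $D_d\in\Z[X]$ by $D_d(x+x^{-1})=x^d+x^{-d}$. For $0\leq p\leq k$, set $u=n-1-2p$, and define $R_p\in\Z[X]$
as follows: $R_p=1$ if $u=0$, $R_p=D_{u/2}$ if $u$ is even and positive, and $\hat R_p=(x^u-1)/(x-1)$ if $u$ is odd.
Then $(1-x)^\delta x^kR_p(x+x^{-1})$ equals $x^p$ in the first case and $x^p\pm x^{p+u}$ in the others. Hence
\begin{equation}\label{dual}
\chi_p(R_p)=1,\qquad \chi_q(R_p)=0\quad\textnormal{for }0\leq q\leq k,\ q\neq p.
\end{equation}

\begin{lemma}\label{families}
For $0\leq p\leq k$ there is a finite set $\Pp_p$ of admissible polynomials, stable under $P\mapsto P^*$, and there are
non-zero rational numbers $b(P)=b(P^*)$, with the following properties:
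\begin{enumerate}
\item $\sum_{P\in\Pp_p}b(P)P(X)P^*(Y)=R_p(X)R_p(Y)$.
\item All elements of $\Pp_p$ have the same odd order $d_p$.
\item For any $P\in\Pp_p$ and any finite place $w$, some element of $\SO(L_{2,w})$ has characteristic polynomial
$(x-1)^\delta\hat P$. If $\delta=1$, it can be chosen so that its fixed line represents $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_1=\{\pm1,\pm\sqrt3\}$ and $E_2=\{0,\pm\sqrt3\}$. A weighted sum of the polynomials $(X-a)(Y-a^*)$ equals
$1$ for the weights $\frac18$ at $\pm1$ and $-\frac18$ at $\pm\sqrt3$. It also equals $1$ for the weights
$\frac13$ at $0$ and $-\frac16$ at $\pm\sqrt3$, while it equals $XY$ for the weights $\frac38$ at $\pm1$ and
$\frac18$ at $\pm\sqrt3$. Let $v_3$ be the $3$-adic valuation. We take $\Pp_0=\{R_0\}$ and, for $p>0$,
$$\Pp_p=\begin{cases}
\{(D_p-a)R_p\mid a\in E_1\}&\textnormal{if }u=0\textnormal{ or }v_3(u)\leq v_3(p),\\
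\{(D_p-a)(D_{u/2}-a')\mid a,a'\in E_1\}&\textnormal{otherwise, if $u$ is even},\\
\{(D_p-a)R_p\mid a\in E_2\}&\textnormal{otherwise, if $u$ is odd}.
\end{cases}$$
The weights above, or their products, give (1). The factor $D_d-a$ contributes $x^{2d}-ax^d+1$ to $\hat P$. Its roots are
simple. Their orders have $3$-adic valuation $v_3(d)+1$ if $a\in E_1$, and they are divisible by $4$ if $a\in E_2$.
It follows that the two factors of $\hat P$ have no common root, in each case. The odd order is the odd part of
$3p$ if $u=0$, and otherwise it is the odd part of $\mathrm{lcm}(3p,u)$, $\mathrm{lcm}(3p,3u)$, or
$\mathrm{lcm}(p,u)$, respectively. This proves (2).

Write $a=z+z^{-1}$ with $z\in\mu_{12}$. Then $x^{2d}-ax^d+1$ is the characteristic polynomial of the isometry
$(y_1,\dots,y_d)\mapsto(zy_d,y_1,\dots,y_{d-1})$ of $\Oo_K^{\,d}$. It remains to realize $x^u-1$, for $u$ odd, on the
completions of $\Oo_K^{(u-1)/2}\perp\langle1\rangle$. At a non-dyadic place this lattice is a sum of $u$ squares,
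and we use a cyclic permutation. At the dyadic place we use a Coxeter element on $A_{u-1}\perp\langle u\rangle$,
where the roots of $A_{u-1}$ have value $1$. This lattice is isometric to the given one. In fact, both define smooth
quadrics over the residue field, so each is a sum of hyperbolic planes and a line, and both have square determinant.
\end{proof}

In all that follows we fix $J$, and we let $\Pp$ be the disjoint union of the sets $\Pp_p$ with $p\notin J$, which we
call families. Let $N_0$ be a multiple of $12$, and of the order of every root of unity of degree at most $n+1$ over $F$.
Let $\Sigma_0$ be the set of places dividing $N_0$. For $P\in\Pp$, we fix a $k$-tuple $\zz_P$ containing one element of
each pair of inverse roots of $\hat P$. If $j$ is prime to $N_0$, the tuple $\zz_P^j$ belongs in the same way to a polynomial
$P_j$, where $P_j=P$ if $j\equiv\pm1$ modulo $12$, and $P_j=P^*$ otherwise.

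\section{Local geometry of stable lattices}\label{local}

Let $V=V_1\perp FL_2$, where $V_1$ is a quadratic plane over $F$, to be chosen in \S\ref{sieves}, which is indefinite at the
first real place and positive definite at the second. Let $G=\SO(V)$. For each finite place $w$ we fix a uniformizer $\pi$,
and an $F$-embedding of $\overline\Q$ into $\overline{F_w}$. We write $\kappa$ for the size of the residue field.

A semisimple element of $G$ has eigenvalues $x_1^{\pm1},\dots,x_{k+1}^{\pm1}$, and also $1$ when $\delta=1$. Once coordinates are
fixed on a maximal torus over $\overline\Q$, geometric conjugacy classes correspond to orbits of tuples
$(x_1,\dots,x_{k+1})$ under the Weyl group $W$. We call these tuples the lists of the class. The group $W$ permutes and inverts the
coordinates, the number of inversions being even if $n$ is odd. As $n\geq4$, it contains an element $\sigma$ that
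inverts the first coordinate, fixes the second, and fixes or inverts each of the others.
This is where the restriction on $n$ is needed.

We call an element regular if the $2k+2$ numbers $x_i^{\pm1}$ are distinct. Its centralizer in $G$ is then a torus, while its
centralizer in $\mathrm O(V)$ is this torus times $\{\pm1\}^\delta$. Hence, two regular elements in one geometric class that are
conjugate under $\mathrm O(V)$, over some field, are conjugate under $G$ over that field. Orbital integrals are denoted
$O_\gamma(f)=\int_{G_\gamma\backslash G}f(g^{-1}\gamma g)\,dg$. We give volume $1$ to the maximal compact subgroup of each
local torus, and to $\SO(L_w)$ for the lattices $L_w$ below.

The special class $\cc(\lambda,P,j)$ is the class with list $(\lambda,\zz_P^j)$. Here $P\in\Pp$, $j$ is prime to $N_0$, and
$$t=\lambda+\lambda^{-1}\in\Oo,\qquad t>2,\qquad|t^*|<2.$$
Its characteristic polynomial is $(x^2-tx+1)(x-1)^\delta\hat P_j$. For $\gamma\in G(F_w)$ in this class, we let
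$\varepsilon_w(\gamma)$ be the Hilbert symbol $(b,t^2-4)_w$, where $b$ is any non-zero value of the quadratic form on the plane
$\ker(\gamma^2-t\gamma+1)$. For a function $f$ on $G(F_w)$ and a special class $\cc$, we set
$$Z_w(f,\cc)=\sum_\gamma\varepsilon_w(\gamma)O_\gamma(f),$$
where $\gamma$ runs over the $G(F_w)$-conjugacy classes in $\cc$.

The next result is a rank one case of the fundamental lemma (cf. \cite{ll}). The count in its proof is the count of vertices,
by their distance to the stem, in the branch of a quadratic order in the Bruhat-Tits tree, see \cite{eichler}
or \cite[Proposition 2.1]{branches}.

\begin{lemma}\label{unram}
Let $w\notin\Sigma_0$, and let $L_w\subseteq V_w$ be the orthogonal sum of a unimodular lattice and a lattice of rank one.
For $P\in\Pp_p$ and $\cc=\cc(\lambda,P,j)$, we have
$$Z_w\big(\one_{\SO(L_w)},\cc\big)=B_w(p,t)\,(\epsilon\kappa)^{v},$$
where $v$ is the valuation of $P_j(t)$, and $\epsilon=(\pi,t^2-4)_w$. The number $B_w(p,t)$ depends on neither $P$ nor $j$.
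It is not zero if $\cc$ meets $\SO(L_w)$, and it is $0$ or $1$ if $t^2-4$ is a unit.
\end{lemma}

\begin{proof}
The left hand side is the sum of $\varepsilon_w(\gamma)/\vol(G_\gamma\cap\SO(\Lambda))$ over the isometry classes of pairs
$(\Lambda,\gamma)$, where $\Lambda\cong L_w$ and $\gamma\in\SO(\Lambda)$ has the characteristic polynomial of $\cc$.
The reduction of $\hat P_j$ is separable, and it does not vanish at $\pm1$. By Hensel's lemma, $\Lambda$ splits orthogonally
according to the residual eigenvalues of $\gamma$, taken up to inversion and Galois conjugacy. A summand whose residual
eigenvalues are not $\pm1$ is a hermitian lattice for an unramified quadratic algebra, so its Jordan components have even rank.
By the hypothesis on $L_w$, it is unimodular.

Consider first the pairs with $\Lambda=\Lambda_1\perp\Lambda_2$, where $\Lambda_2$ is the kernel of $\hat P_j(\gamma)$.
The pair $(\Lambda_2,\gamma)$ is unique up to isometry, its automorphism group has volume $1$, and $\Lambda_2$ has determinant $u^\delta$ by
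Lemma \ref{families}(3). The isometry class of $\Lambda_1$ therefore depends only on $p$, and so does the contribution
$B_w(p,t)$ of these pairs, for fixed $t$. When $\delta=1$, the fixed line of $\gamma$ is determined by $t$ and $\det\Lambda_1$.
Witt's cancellation theorem then shows, for either value of $\delta$, that all these pairs have the same sign $\varepsilon_w$.
If $t^2-4$ is a unit, there is at most one of them, and it contributes $1$. If $v=0$, there are no other pairs.

Assume $v>0$. Then $t^2-4$ is a unit, and $P_j$ has a unique root $a\in\Oo_w$ congruent to $t$. The valuation of $t-a$ is $v$.
The summand $\Lambda'$ belonging to $(x^2-tx+1)(x^2-ax+1)$ is a unimodular hermitian plane over the ring $\Oo_E$ of integers in
$E=F_w[x]/(x^2-tx+1)$. Its quotient by the sum of its two eigenlattices is $\Oo_E/\pi^h$, for some $h$, and stability under $\gamma$
means $h\leq v$. Each $h$ gives one isometry class of pairs, and the underlying quadratic lattice does not depend on $h$.
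The eigenlattices have norm $\pi^h\Oo_w$, whence $\varepsilon_w=\epsilon^h$. The automorphisms are the pairs of norm one units that
are congruent modulo $\pi^h$, a subgroup of index $\kappa^h-\epsilon\kappa^{h-1}$ when $h>0$. The case $h=0$ is the one in the preceding
paragraph, and
$$1+\sum_{h=1}^v\epsilon^h(\kappa^h-\epsilon\kappa^{h-1})=(\epsilon\kappa)^v.$$
The result follows.
\end{proof}

Now let $w\in\Sigma_0$. Choose $\lambda_w\in\Oo_w$, different from $1$, but so close to it that any $\lambda\in F_w$ with
$|\lambda-1|\leq|\lambda_w-1|$ is a square, and satisfies $|\lambda-1|<|\zeta-1|$ for $1\neq\zeta\in\mu_{N_0}$. Assume
that $V_{1,w}$ has a hyperbolic basis $e,e'$, and set $L_w=(\Oo_we+\Oo_we')\perp L_{2,w}$. For a unit $c$ and a positive integer $r$, define
$$X_w(c)=\{g\in\SO(L_w)\mid ge\equiv ce,\ ge'\equiv c^{-1}e'\pmod{\pi^rL_w}\}.$$
These sets are cosets of the group $X_w(1)$, and $X_w(c)X_w(c')=X_w(cc')$.

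\begin{lemma}\label{ram}
If $r$ is large enough, there are positive rational numbers $c_w(P)$, depending only on $w$, $\lambda_w$, $r$ and $P$,
with the following property. For $\cc=\cc(\lambda,P,j)$, the number $Z_w\big(\one_{X_w(\lambda_w^j)},\cc\big)$ equals $c_w(P)$ if
$\lambda$ or $\lambda^{-1}$ lies in $\lambda_w^j+\pi^r\Oo_w$, and it vanishes otherwise.
\end{lemma}

\begin{proof}
Set $c=\lambda_w^j$. The distances from $c$ to $c^{-1}$, and to each element of $\mu_{N_0}$, are positive and independent of $j$.
Below, $d$ is a constant that depends only on them. Let $g\in X_w(c)$ lie in $\cc$, and let $Q$ be its characteristic polynomial.
Then $\pi^r$ divides $Q(c)$. By Hensel's lemma, one of $\lambda^{\pm1}$, say $\lambda$, lies in $c+\pi^{r-d}\Oo_w$.
The projections of $e$ and $e'$ on the eigenlines of $\lambda$ and $\lambda^{-1}$ are congruent to $e$ and $e'$ modulo $\pi^{r-d}$. They span a
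unimodular hyperbolic plane, so $g$ is conjugate under $\SO(L_w)$ to $\mathrm{diag}(\lambda,\lambda^{-1})\oplus m$, with $m\in\SO(L_{2,w})$.
In particular, $\varepsilon_w(g)=1$.

Assume that $g$ has this form, and let us measure the set of all $y\in\SO(L_w)$ with $y^{-1}gy\in X_w(c)$.
For such a $y$ we have $ye=ae+a'e'+z$ and $ye'=be'+b'e+z'$, where $z,z'\in L_{2,w}$, and where $a',b',z,z'$ vanish modulo $\pi^{r-d}$.
Both vectors are isotropic, so $a'$ and $b'$ vanish modulo $\pi^r$ once $r>2d$. The condition on $y$ becomes
$$\lambda\equiv c,\qquad(m-\lambda)z\equiv(m-\lambda^{-1})z'\equiv0\pmod{\pi^r}.$$
By the Iwahori factorization, $(z,z')$ is uniformly distributed near $0$. When $\lambda\equiv c$, the measure is therefore a rational
constant times $|\det(m-\lambda)\det(m-\lambda^{-1})|_w^{-1}$, a number depending only on $P$.

We conclude that $Z_w$ is this measure times the sum of the orbital integrals of $\one_{\SO(L_{2,w})}$ over the
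classes of $m$ in one geometric class. This sum is rational, and it is positive by Lemma \ref{families}(3). It depends only on the
characteristic polynomial, as $L_2$ has improper isometries. It is independent of $j$, as $m$ and $m^j$ have the same
centralizer and the same stable lattices.
\end{proof}

We fix such an $r$ at each place of $\Sigma_0$. We need two more kinds of places, both outside $\Sigma_0$:
\begin{itemize}
\item At a split place, $L_w$ is unimodular, and it is the orthogonal sum of $k+1$ hyperbolic planes and $\langle1\rangle^\delta$.
\item At an inert place, $\Oo_{K,w}$ is anisotropic and $L_w=\Oo_{K,w}^{(\pi)}\perp L_{2,w}$, where the first plane is scaled by $\pi$.
\end{itemize}
In either case, let $T_w$ be the group of rotations of the $k+1$ planes. We choose coordinates on it in such a way that they give a list of
each element. Let $\bar T_w\subseteq T_w$ be the subgroup $\mu_{\kappa-1}^{k+1}$ or $\mu_{\kappa+1}^{k+1}$, respectively.
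Let $K_w$ be the kernel of the action of $\SO(L_w)$ on $L_w^\#/L_w$ and $L_w/\pi L_w^\#$, where $L_w^\#$ is the dual lattice.
Its pro-order is a power of the residual characteristic, and it is normalized by the maximal compact subgroup of $T_w$.

\begin{lemma}\label{depthzero}
Let $w$ be a split or inert place, and let $x\in\bar T_w$ be regular. Then $O_\gamma(\one_{xK_w})$ equals
$\vol(K_w)/\vol(T_w\cap K_w)$ if $\gamma$ is conjugate to an element of $x(T_w\cap K_w)$, and it vanishes otherwise.
\end{lemma}

\begin{proof}
An element of $xK_w$ is, in a unique way, a commuting product of an element whose order is prime to $\kappa$ and an element of $K_w$.
By the Schur-Zassenhaus theorem, the first factor is $K_w$-conjugate to $x$. Since the centralizer of $x$ is $T_w$, the element is
conjugate into $x(T_w\cap K_w)$. For $\gamma$ in the latter set, the same argument shows that $g^{-1}\gamma g\in xK_w$ if and only if
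$g\in T_wK_w$.
\end{proof}

\section{On sieves}\label{sieves}

Choose a multiple $N$ of $2N_0$, with the same prime factors, such that $\lambda_w^N\equiv1$ modulo $\pi^r$ for all
$w\in\Sigma_0$. Write $N=N_2N'$, where $N_2$ is a power of $2$ and $N'$ is odd.
A type is a pair $(P,Z)$, where $P\in\Pp$ and $Z$ is a set of monic irreducible factors of $P$ over $F$. We take a finite set $\Ii$ of labels.
Each label $i$ has a type and a sign $s_i=\pm1$, and every type occurs. We assume that
\begin{equation}\label{signs}
\sum_{i\textnormal{ of type }(P,Z)}s_i=(-1)^{|Z|}m(P)
\end{equation}
for certain integers $m(P)$, which are chosen at the end of \S\ref{proofs}. Types and families are regarded as subsets of $\Ii$.
For $\nu\in\Z^\Ii$ and $U\subseteq\Ii$, we write $\nu_U=\sum_{i\in U}\nu_i$ and $|\nu|=\nu_\Ii$. A test pair $(U,d)$ consists either
of a union $U$ of families and $d=N'$, or of a single type $U$ in the family $\Pp_p$ and $d=d_p$.

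We now list the auxiliary places. Each of them comes with a root of unity $\lambda_w$, a subgroup $A_w\subseteq\bar T_w$, and a character
$\psi_w:A_w\rightarrow\{\pm1\}$. Furthermore, each label $i$ of type $(P,Z)$ is given a tuple $x_{i,w}\in\bar T_w$ in the $W$-orbit of
$(\lambda_w,\zz_P)$. At the inert places we take $A_w=1$. They are the following:
\begin{itemize}
\item One place $w_0$, where $\lambda_w$ has order $N$ and $x_{i,w}=(\lambda_w,\zz_P)$ for every label.
\item One place $w_\Phi$ for each $P\in\Pp$ and each irreducible factor $\Phi$ of $P$, where $\lambda_w$ has order $N_2$.
We reorder $(\lambda_w,\zz_P)$ as $(\lambda_w,\zeta_\Phi,\dots)$, where $\zeta_\Phi$ is a root of $\hat\Phi$. The labels of type $(P,Z)$
get this tuple if $\Phi\notin Z$, and they get it with the first two coordinates interchanged if $\Phi\in Z$.
The labels belonging to any other $P'\in\Pp$ get $(\lambda_w,\zz_{P'})$.
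\end{itemize}
Each split place comes with a subset $U\subseteq\Ii$. The tuple $x_{i,w}$ has $\lambda_w$ as its first coordinate if $i\in U$,
and as its second coordinate otherwise. There are four kinds. For the first three we specify an even integer $D$, and we set
$$A_w=\mu_D\times\mu_D\times\mu_N^{k-1},\qquad\psi_w(\alpha)=(\alpha_1\alpha_2)^{D/2}.$$
\begin{enumerate}
\item[(A)] For each $U\subseteq\Ii$ and each divisor $d'\geq4$ of $N_2$, we take two places with identical data, where $D=2N$ and
$\lambda_w^{2N}$ has order $d'$.
\item[(B)] For each test pair $(U,d)$ and each divisor $d'>1$ of $d$, we take a place where $D=2N$ and $\lambda_w^{2N}$ has order $2d'$.
\item[(C)] For each test pair $(U,d)$, each $\eta\neq1$ in $\mu_d$, and each choice of one root $\zeta_P$ of every $\hat P$ and one sign
for every type, we take a place where $D=2N_2$ and $\lambda_w=\xi\eta$, with $\xi$ of order $4N_2$. The remaining one of the first two
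coordinates of $x_{i,w}$ is $\zeta_P^{\pm1}$, with the sign chosen for the type $(P,Z)$ of $i$.
\item[(D)] Fix odd representatives, including $1$ and $-1$, of the non-zero classes modulo $N'$. For each representative $a$, and
each complement $U$ of a family, we take a place where $\lambda_w^{2N}$ has order $2N'$, and
$$A_w=\{\alpha\in\bar T_w\mid(\alpha_1^a\alpha_2)^{2N}=\alpha_3^N=\dots=\alpha_{k+1}^N=1\},\qquad
\psi_w(\alpha)=(\alpha_1^a\alpha_2)^N.$$
\end{enumerate}
Unspecified coordinates are arbitrary. The tuples in (C) exist because of the element $\sigma\in W$. By Dirichlet's theorem, we can choose
distinct places for all these data, with $\kappa\equiv-1$ modulo $N$ in the inert case, and with all the required roots of unity in $F_w$ in
the split case. Only the places of kind (A) depend on the set of labels. The others depend just on the set of types, and we choose them first.
Let $\Sigma$ be the union of $\Sigma_0$ with the set of auxiliary places.

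Next, choose $t_0\in\Oo$, with $t_0>2$ and $|t_0^*|<2$, that is very close to $\lambda_w+\lambda_w^{-1}$ at every $w\in\Sigma$. This is possible
because a congruence class in $\Oo$ is discrete in $\mathbb R^2$, and it contains elements $t$ with $t$ arbitrarily large and $t^*$
arbitrarily small. Let $\lambda_0>1$ satisfy $\lambda_0+\lambda_0^{-1}=t_0$. The field $F(\lambda_0)$ has both real and complex places, so it is not
abelian over $\Q$. We can therefore adjust our embeddings, without changing them on roots of unity, in such a way that $\lambda_0$ is close to
$\lambda_w$ at every $w\in\Sigma$. Since $\Oo$ is a principal ideal domain, the product of the inert places has a generator $b_0$ with $b_0^*>0$.
Let $V_1$ be $F(\lambda_0)$, with $b_0$ times the norm form, and set $L=\Oo[\lambda_0]\perp L_2$. At the places of $\Sigma_0$ we replace $L_w$ by the
lattice in Lemma \ref{ram}. At every finite place, $L_w$ now has the shape required in \S\ref{local}.

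For $\nu\in\Z^\Ii$ set $x_w^\nu=\prod_ix_{i,w}^{\nu_i}$. For $\alpha\in\prod_wA_w$, define $Y_{\nu,\alpha}\subseteq G(\A_f)$ by
$$Y_{\nu,\alpha}=\prod_{w\in\Sigma_0}X_w\big(\lambda_w^{|\nu|}\big)\times\prod_{w\in\Sigma\smallsetminus\Sigma_0}x_w^\nu\alpha_wK_w
\times\prod_{w\notin\Sigma}\SO(L_w).$$
These sets are cosets of one compact open subgroup. They depend multiplicatively on the image of $(\nu,\alpha)$ in the finite
group $C=(\Z/N_1\Z)^\Ii\times\prod_wA_w$, for a suitable multiple $N_1$ of $N$. Write $s^\nu=\prod_is_i^{\nu_i}$ and $\psi=\prod_w\psi_w$,
and define two compact open subgroups by
$$\Kk=\bigcup_{s^\nu\psi(\alpha)=1}Y_{\nu,\alpha},\qquad\Kk'=\bigcup_{s^\nu\psi(\alpha)=(-1)^{|\nu|}}Y_{\nu,\alpha}.$$
Both unions run over subgroups of index $2$ in $C$. If $e_\Kk=\one_\Kk/\vol(\Kk)$, it follows that $e_\Kk-e_{\Kk'}$ is a positive multiple of
\begin{equation}\label{oddsum}
\sum_{|\nu|\textnormal{ odd}}s^\nu f_\nu,\qquad\textnormal{where }f_\nu=\sum_\alpha\psi(\alpha)\one_{Y_{\nu,\alpha}}=\bigotimes_wf_{\nu,w},
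\end{equation}
and where $\nu$ runs modulo $N_1$.

We call a function on $G(\A_f)$ null if it is a linear combination of differences between a locally constant compactly supported
function and one of its conjugates. A null function vanishes at $1$, its orbital integrals vanish, and so does its integral against any character.
The purpose of the split places is to make most terms in (\ref{oddsum}) null. Let $\{e_i\}$ be the standard basis of $\Z^\Ii$, and set
$$\Theta=\{\nu\in N_2\Z^\Ii\mid d\textnormal{ divides }\nu_U\textnormal{ for every test pair }(U,d)\}.$$

\begin{lemma}\label{sieve}
The function $s^\nu f_\nu$ depends only on $\nu$ modulo $\Theta$. If $|\nu|$ is odd and $f_\nu$ is not null, then
$\nu\in je_i+\Theta$ for a unique label $i$ and a unique $j\in(\Z/N\Z)^*$.
\end{lemma}

\begin{proof}
Let $\nu\in\Theta$. Outside the places of kind (A), the tuple $x_{i,w}$ depends only on the type of $i$. By Lemma \ref{families}(2), the roots
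of the polynomials $\hat P$ then contribute nothing to $x_w^\nu$. At an inert place we get $x_w^\nu=1$. At a place of kind (B), (C) or (D) we get
$x_w^\nu=(\lambda_w^{\nu_U},\lambda_w^{|\nu|-\nu_U},1,\dots,1)$, which lies in the kernel of $\psi_w$, since both exponents are divisible by $4d$,
where $d=N'$ for the kind (D). At a place of kind (A) we have $x_w^\nu\in A_w$, and the sign $\psi_w(x_w^\nu)$ occurs twice.
Finally, $N$ divides $|\nu|$, and $s^\nu=1$. This proves the first statement.

Now let $|\nu|$ be odd, let $w$ be a split place, and write $x_w^\nu=(x_1,\dots,x_{k+1})$. Suppose that $w$ is of kind (A), (B) or (C), and that
$x_1^D=-1$. Then $\sigma$ preserves $A_w$ and $\psi_w$, and it multiplies $x_w^\nu$ by an element of $A_w$ on which $\psi_w=-1$.
Hence $f_{\nu,w}$ is conjugate to its negative, and $f_\nu$ is null. The same holds if $w$ is of kind (D) and
$(x_1^ax_2)^{2N}=-1$, as we see by inverting the first two coordinates. Assume that neither situation ever occurs.

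By (A), every even sum $\nu_U$ is divisible by $N_2$. Among three odd integers there are two whose sum is $2$ modulo $4$. Thus there is
exactly one label $i$ with $\nu_i$ odd, and all the other entries are divisible by $N_2$.

By (B), $\nu_U$ is prime to $d$ for every test pair with $i\in U$. In particular, $j=|\nu|$ is prime to $N$.

Let $(U,d)$ be a test pair with $i\in U$. At a corresponding place of kind (C) we have $x_1=(\xi\eta)^{\nu_U}y$, where
$y=\prod_\tau\zeta_P^{\pm\nu_\tau}$ is a product over the types $\tau=(P,Z)$ outside $U$. Each factor has odd order. If $1\neq y\in\mu_d$, we can choose
$\eta$ with $\eta^{\nu_U}y=1$, and then $x_1^D=-1$. So $y\in\mu_d$ implies $y=1$. Take first for $U$ the family of $i$, with $d=N'$. Then $y=1$ for all choices
of roots and signs. Changing one sign, we see that $d_p$ divides $\nu_\tau$ for each type $\tau$ in any other family $\Pp_p$.
Take next for $U$ the type of $i$. Only the family of $i$ contributes to $y$, whence again $y\in\mu_d$, and we obtain the same divisibility
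for the remaining types in this family.

Finally, let $U$ be the complement of a family not containing $i$, and set $b=|\nu|-\nu_U$. If $N'$ does not divide $b$, there is a
representative $a$ with $a\nu_U+b\equiv0$ modulo $N'$. As $a\nu_U+b$ is odd, the corresponding place of kind (D) has $(x_1^ax_2)^{2N}=-1$.
Hence $N'$ divides $b$. These divisibilities say that $\nu-je_i\in\Theta$. The uniqueness is clear.
\end{proof}

\begin{lemma}\label{torsion}
The groups $G(F)\cap\Kk$ and $G(F)\cap\Kk'$ are torsion-free.
\end{lemma}

\begin{proof}
Let $\gamma\in G(F)\cap Y_{\nu,\alpha}$ have finite order. Then $\gamma^N=1$, so the coordinates of each $x_w^\nu\alpha_w$ lie in $\mu_N$.
At the places of kinds (A) and (B), the first coordinate gives $\lambda_w^{2N\nu_U}=1$. This means that $\nu\in\Theta$.
Hence $\gamma\in K_{w_0}$, a group of pro-order prime to $N$, and $\gamma=1$.
\end{proof}

From now on, $j$ runs over a fixed set of representatives of $(\Z/N\Z)^*$, containing $1$ and $-1$.

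\begin{lemma}\label{uniform}
Let $w$ be a split place, and let $i$ be a label of type $(P,Z)$, with $P\in\Pp_p$. Up to conjugation, $f_{je_i,w}$ depends only on $P$ and $j$.
Furthermore,
$$Z_w\big(f_{je_i,w},\cc(\lambda,P,j)\big)=c_w(P)\,\omega_w(p,j,\lambda),$$
where $c_w(P)$ is a positive integer depending only on the data at $w$ and on $P$, and it equals $1$ unless $w$ is of kind (C).
We have $\omega_w(p,1,\lambda_0)\neq0$, while $\omega_w(p,j,\lambda)=0$ if $\lambda$ is congruent to an element of $\mu_N$.
\end{lemma}

\begin{proof}
For the kinds (A), (B) and (C), the pair $(A_w,\psi_w)$ is preserved by $\sigma$ and by the interchange of the first two coordinates.
Moreover, the kernel of $\psi_w$ contains $\mu_N^{k+1}$ for the kinds (A), (B) and (D), and it contains $1\times1\times\mu_N^{k-1}$ for the kind (C).
For the kind (D), the position of $\lambda_w$ depends only on the family. The first statement follows.

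Every tuple in $x_{i,w}^jA_w$ has one of its first two coordinates outside $\mu_N$. So $Z_w$ vanishes unless $\lambda\in F_w$ is congruent to a root
of unity $\bar\lambda\in\mu_{\kappa-1}$ outside $\mu_N$. In that case $(\bar\lambda,\zz_P^j)$ is regular, there is one local class, and $\varepsilon_w=1$.
Extend $\psi_w$ by zero. By Lemma \ref{depthzero}, $Z_w$ is a constant times the sum of $\psi_w(yx_{i,w}^{-j})$ over the tuples $y$ in the
$W$-orbit of $(\bar\lambda,\zz_P^j)$. The number of these tuples with two given first coordinates is a constant.

For the first three kinds, we can assume that $x_{i,w}=(\lambda_w,\zeta,\dots)$. A tuple $y$ contributes only if $y_1=\bar\lambda^{\pm1}$, and if $y_2$ is
a root of $\hat P_j$ in $\zeta^j\mu_D$. The number of such roots does not depend on $j$, and it is $2k$ if $D=2N$. They satisfy
$(y_2\zeta^{-j})^{D/2}=1$. The sum is therefore a constant, times this number, times
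$$\psi_w(\bar\lambda\lambda_w^{-j},1,\dots,1)+\psi_w(\bar\lambda^{-1}\lambda_w^{-j},1,\dots,1).$$
For $j=1$ and $\bar\lambda=\lambda_w$ the last expression is $1$, since $\lambda_w^{2D}\neq1$.

For the kind (D), let $g_0=a$ if $i\in U$, and $g_0=1$ otherwise. The sum is a constant times the sum of those of the four numbers
$(\bar\lambda^g\lambda_w^{-jg_0})^N$, for $g=a,-a,1,-1$, that equal $\pm1$. For $j=1$ and $\bar\lambda=\lambda_w$, a term occurs only if
$g\equiv g_0$ modulo $N'$. By the choice of the representatives this means $g=g_0$, so the sum is positive.
\end{proof}

For $P\in\Pp$, take a label $i$ of type $(P,\emptyset)$. Let $\varphi_{P,j}$ be the function obtained from $f_{je_i}$ on replacing,
at each place $w=w_\Phi$ attached to $P$, the factor $\one_{xK_w}$ by $\one_{xK_w}-\one_{x'K_w}$. Here $x=x_{i,w}^j$, and $x'$ is $x$ with
its first two coordinates interchanged. By (\ref{signs}), (\ref{oddsum}), Lemma \ref{sieve} and Lemma \ref{uniform}, there is a constant $c_0>0$ such that
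\begin{equation}\label{reduction}
e_\Kk-e_{\Kk'}=c_0\sum_j\sum_{P\in\Pp}m(P)\varphi_{P,j}+(\textnormal{a null function}).
\end{equation}

\section{Proof of Theorem \ref{tech} and Theorem \ref{main}}\label{proofs}

We use freely the theorems of Hasse-Minkowski and of strong approximation, Hasse's norm theorem, and Hilbert's reciprocity law with its converse,
all of which can be found in \cite{omeara}. We also recall the description of isometries in \cite{milnor}. If $\gamma\in G(F)$ is regular,
each irreducible factor of its characteristic polynomial is closed under inversion of the roots, because $V$ is definite at the second real place.
A factor other than $x-1$ defines a field $E$ with an involution, whose fixed field we call $E_0$. The corresponding subspace of $V$ is
a line over $E$, with a form $\mathrm{Tr}_{E_0/F}(by\bar y)$. The classes of the elements $b\in E_0^*$ modulo norms from $E$ determine
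$\gamma$ up to conjugacy in its geometric class, and the same holds locally. In particular, $\gamma$ is determined by its local conjugacy classes.

Let $\cc$ be a geometric class with an eigenvalue $e^\ell>1$. For a function $f$ on $G(\A_f)$, set
$$\mathcal N(f,\cc)=\sum_\gamma v(\gamma)O_\gamma(f),\qquad
v(\gamma)=\frac{\vol\big(G_\gamma(F)\backslash G_\gamma(\A)\big)}{\vol\big(\langle\gamma\rangle\backslash G_\gamma(F_\infty)\big)},$$
where $\gamma$ runs over the $G(F)$-conjugacy classes in $\cc$.

\begin{lemma}\label{vanish}
We have $\mathcal N(\varphi_{P,j},\cc)=0$, unless $\cc=\cc(\lambda,P,j)$ with $\lambda=e^{\pm\ell}$.
\end{lemma}

\begin{proof}
Assume that some $\gamma\in G(F)$ in $\cc$ has $O_\gamma(\varphi_{P,j})\neq0$. Its characteristic polynomial $Q$ has coefficients in $\Oo$.
At a place $w_\Phi$ attached to $P$, it reduces to the separable polynomial $(x-\lambda_w^j)(x-\lambda_w^{-j})(x-1)^\delta\hat P_j$.
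In particular, $\gamma$ is regular. Let $Q_1$ be the irreducible factor of $Q$ vanishing at $e^{\pm\ell}$. All conjugates of a root of $Q/Q_1$ lie on the unit
circle. By Kronecker's theorem these roots lie in $\mu_{N_0}$. Since $\lambda_w^j\notin\mu_{N_0}$, we conclude that $Q/Q_1$ divides $(x-1)^\delta\hat P_j$.
If they are equal, then $Q_1$ is quadratic and $\cc$ is as stated.

Otherwise, there is a factor $\Phi$ of $P$ such that $\zeta_\Phi^j$ is not a root of $Q$. At $w=w_\Phi$, both $\lambda_w^j$ and $\zeta_\Phi^j$
are then residual roots of $Q_1$. Let $E/E_0$ be the extension defined by $Q_1$. These two roots define two places of $E_0$ over $w$, both inert in $E$.
Choose $c\in E_0^*$ that is a local norm from $E$ everywhere except at these two places.

Let $\gamma\in G(F)$ be any element of $\cc$ whose orbital integral at $w$ is not zero. Multiply by $c$ the element $b$ belonging to $Q_1$. At every
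place other than $w$, this does not alter the pair $(V,\gamma)$, up to isometry. At $w$, it scales the first two planes by $\pi$, which
interchanges their isometry classes. The new space is therefore isometric to $V$, and we obtain an element $\gamma'\in G(F)$ in $\cc$.
It is conjugate to $\gamma$ outside $w$, while at $w$ one of them is conjugate into $xK_w$ and the other into $x'K_w$. The map $\gamma\mapsto\gamma'$ is
an involution on conjugacy classes, and the two centralizers are isomorphic. By Lemma \ref{depthzero}, the contributions of
$\gamma$ and $\gamma'$ cancel.
\end{proof}

\begin{lemma}\label{evaluate}
For $P\in\Pp_p$, we have
$$\mathcal N\big(\varphi_{P,j},\cc(\lambda,P,j)\big)=c(P)\,\omega(p,j,\lambda)\,P_j(t)P_j^*(t^*).$$
Here $c(P)$ is a non-zero rational number that does not depend on the set of labels or on $t_0$, while $\omega$ does not depend on the
element $P$ of the family. Furthermore, $\omega(p,1,\lambda_0)\neq0$.
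\end{lemma}

\begin{proof}
Let $\Sigma_P$ be the set of places $w_\Phi$ attached to $P$. At an inert place, the orbital integrals vanish unless $\lambda$ is congruent to $\lambda_w^j$,
or to $\lambda_w^{\pm j}$ if $n$ is even. This condition does not involve $P$, and we assume it. By Lemma \ref{depthzero}, one local class contributes at each inert
place outside $\Sigma_P$, and it has $\varepsilon_w=-1$. At each place in $\Sigma_P$ two classes contribute, and the orbital integral of each is a
constant times $-\varepsilon_w(\gamma)$.

Choose a contributing local class at every place outside $\Sigma_P$. There is only one class at each real place, with $\varepsilon_w=1$. We claim that these
data come from exactly one contributing global class. The irreducible factors of $\hat P_j$ correspond to the places $w_\Phi\in\Sigma_P$.
Switching between the two classes at $w_\Phi$ changes the invariant $b$ of the corresponding factor at one place, and it does not affect the other factors of $\hat P_j$.
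Thus, exactly one choice of classes on $\Sigma_P$ satisfies the reciprocity law for all these factors. For this choice the local invariants come from global ones, which
define a space of dimension $2k$ with an isometry. This space is represented by $V$ locally, and hence globally. Its orthogonal complement has, at each place, an
isometry with characteristic polynomial $(x^2-tx+1)(x-1)^\delta$. If $\delta=1$, the fixed line has a prescribed global determinant, so it can be split off globally.
The remaining plane has discriminant $t^2-4$ locally, hence globally, and it has a rotation of trace $t$. By Witt's theorem, the resulting element of $G(F)$
has the given local classes. The claim follows.

The centralizer is the product of a torus defined by $t$ and a torus $T_P$ defined by $\hat P$, which is compact at infinity. Hence $v(\gamma)$ is a
positive function of $t$ times the rational number $v(P)=\vol\big(T_P(F)\backslash T_P(\A_f)\big)$. By reciprocity,
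$\prod_{w\in\Sigma_P}\varepsilon_w(\gamma)=\prod_{w\notin\Sigma_P}\varepsilon_w(\gamma)$. Up to a non-zero factor depending only on $t$, we conclude that
$\mathcal N$ equals $(-1)^{|\Sigma_P|}v(P)\prod_wZ_w$, where $w$ runs over the finite places that are not among our inert places.
The factors $Z_w$ are given by Lemmas \ref{unram}, \ref{ram} and \ref{uniform}.

It remains to compute $\prod_{w\notin\Sigma}(\epsilon\kappa)^v$, assuming that no factor at $\Sigma$ vanishes. Under this assumption $t\pm2$ and $P_j(t)$ are
units at the auxiliary places. At $w\in\Sigma_0$, the numbers $t\pm2$ are squares, since $\lambda$ is, and $|P_j(t)|_w=|P_j(2)|_w=|P(2)|_w$. The product formula gives
$$\prod_{w\notin\Sigma}\kappa^v=|P_j(t)P_j^*(t^*)|\prod_{w\in\Sigma_0}|P(2)|_w.$$
To find the sign, consider the symbol
$$\big(t-2,P_j(t)P_j(2)\big)_w\,\big(t+2,P_j(t)P_j(-2)\big)_w,$$
and note that $P_j(\pm2)$ are units outside $\Sigma_0$. The symbol is trivial on $\Sigma$ and at the first real place. At the second real place it is the sign of
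$P_j^*(t^*)$. At a finite place $w\notin\Sigma$ it equals $\epsilon^v$. This is clear if $t^2-4$ is a unit, while if $t\equiv\pm2$ then $v=0$ and
$P_j(t)P_j(\pm2)$ is a square. As $P_j(t)>0$, reciprocity shows that $\prod_{w\notin\Sigma}\epsilon^v$ is the sign of $P_j(t)P_j^*(t^*)$. The formula follows, with
$$c(P)=(-1)^{|\Sigma_P|}\,v(P)\prod_{w\in\Sigma_0}|P(2)|_w\,c_w(P)\prod_{w\textnormal{ of kind (C)}}c_w(P).$$
For $j=1$ and $\lambda=\lambda_0$, the factors at $\Sigma$ are non-zero by the choice of $\lambda_0$. The factors $B_w(p,t_0)$ are non-zero since $\lambda_0$
preserves $\Oo[\lambda_0]$, and Lemma \ref{families}(3) provides the required isometry of $L_{2,w}$. Almost all of them equal $1$.
\end{proof}

\paragraph{Proof of Theorem \ref{tech}.}
Let $\mathcal H$ be the two-sheeted hyperboloid of $V$ at the first real place, and set $X_\Kk=G(F)\backslash\big(\mathcal H\times G(\A_f)\big)/\Kk$.
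This space is compact, as $V$ is anisotropic. By strong approximation, its connected components correspond to the cosets of $\theta(\Kk)$ in an abelian group
$\Pi$, which does not depend on $\Kk$, where $\theta:G(\A_f)\rightarrow\Pi$ is induced by the spinor norm. Every ideal of $\Oo$ has a generator that is positive at the
second real place. Hence $\Pi$ is generated by the unit ideles and the interchange of the two sheets. Each unit idele is the spinor norm of an element
normalizing all the sets $Y_{\nu,\alpha}$. In fact, we can use the integral rotations of $V_1$ on $\Sigma_0$, the maximal compact subgroup of $T_w$ at the auxiliary places, and
$\SO(L_w)$ elsewhere. It follows that all components of $X_\Kk$ are isometric. By Lemma \ref{torsion}, they are copies of one hyperbolic manifold $M$, which is
the quotient of one sheet by its stabilizer in $G(F)\cap\Kk$. In the same way, $\Kk'$ defines a manifold $M'$. Both are orientable and arithmetic, and they are commensurable.

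The number of components of $X_\Kk$ is the sum of the integrals $\int e_\Kk\cdot(\chi\circ\theta)$ over the characters $\chi$ of $\Pi$. The spinor norm of a plane rotation
depends only on its eigenvalues and on the discriminant of the plane, and it is trivial on $K_w$. It has, therefore, the same constant value on the sets $xK_w$ and $x'K_w$ in
the definition of $\varphi_{P,j}$. By (\ref{reduction}), $X_\Kk$ and $X_{\Kk'}$ have the same number $h$ of components. Evaluating (\ref{reduction}) at $1$ we get
$\vol(\Kk)=\vol(\Kk')$. Hence $M$ and $M'$ have the same volume.

The usual unfolding of orbital integrals shows that $2\mathcal N(e_\Kk,\cc)$ is the sum of $1/\mu(\gamma)$ over the oriented closed geodesics of $X_\Kk$ in the class $\cc$.
The factor $2$ accounts for the two sheets. Since the numbers $c(P)$ do not depend on the labels, we can choose the labels in such a way that
$m(P)=m_0b(P)/c(P)$ for a positive integer $m_0$. Let $\ell>0$, set $t=e^\ell+e^{-\ell}$, and let $0\leq q\leq k$. If $t$ belongs to no special class, then
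$S_q(M,\ell)=S_q(M',\ell)$ by (\ref{reduction}) and Lemma \ref{vanish}. Otherwise, (\ref{weights}) and Lemma \ref{evaluate} show that $S_q(M,\ell)-S_q(M',\ell)$ is a
non-zero multiple of
$$\sum_{p\notin J}\ \sum_{j,\lambda}\omega(p,j,\lambda)\sum_{P\in\Pp_p}b(P)\chi_q(P_j)P_j^*(t^*).$$
Here $\lambda$ runs over $e^{\pm\ell}$ if $n$ is odd, while $\lambda=e^\ell$ if $n$ is even, since both values define the same class in that case.
By Lemma \ref{families}(1), the inner sum is $\chi_q(R_p)R_p(t^*)$. By (\ref{dual}), the whole expression vanishes if $q\in J$.

Assume now that $q\notin J$, and take $e^\ell=\lambda_0$. Only $p=q$ contributes, and $R_q(t_0^*)\neq0$ because the roots of $R_q\in\Z[X]$ lie in $[-2,2]$.
The condition at $w_0$ leaves just two terms, one with $j=1$ and class $\cc=\cc(\lambda_0,P,1)$, and one with $j=-1$ and class $\cc^{-1}$. They are equal, since
$\varphi_{P,-1}(g)=\varphi_{P,1}(g^{-1})$. Their sum is $2\omega(q,1,\lambda_0)R_q(t_0^*)\neq0$, whence $S_q(M)\neq S_q(M')$.
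\qed

\medskip

\paragraph{Proof of Theorem \ref{main}.}
If $M$ and $M'$ have different volumes, then $I(M,M')$ is empty and (2) holds. Otherwise, Proposition \ref{trace} says that the complement of $I(M,M')$ is the
union of the pairs $\{q,q+1\}$ for which $S_q(M)\neq S_q(M')$, so it has no isolated element.

Conversely, assume (2). The complement of $I$ is the union of the pairs $\{q,q+1\}$ that it contains, and the set of these $q$ is invariant under $q\mapsto n-1-q$.
If it is empty, we take $M=M'$. If not, we apply Theorem \ref{tech} to the set $J$ of all $q\in\{0,\dots,k\}$ such that $\{q,q+1\}$ meets $I$.
\qed

\section{Further consequences and examples}

\begin{proposition}
Let $M$ and $M'$ be hyperbolic $n$-manifolds.
\begin{enumerate}
\item If they are $1$-isospectral, they are $0$-isospectral.
\item If they are isospectral in the degrees $p-1$ and $p+1$, they are $p$-isospectral.
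\end{enumerate}
For $n\geq4$, every implication between isospectrality in a set of degrees and isospectrality in another degree follows from these two rules and Hodge duality.
\end{proposition}

\begin{proof}
Both rules follow from Proposition \ref{trace}. A symmetric set is closed under them, and under their duals, precisely when its complement has no isolated element.
Every such set occurs, by Theorem \ref{main}.
\end{proof}

\begin{example}
The non-empty proper sets of isospectral degrees are $\{0,4\}$ and $\{2\}$ in dimension $4$. In dimension $5$ they are $\{0,5\}$, $\{2,3\}$ and $\{0,1,4,5\}$.
In the latter dimension, the three families of Lemma \ref{families} are
$$\Pp_0=\{X^2-2\},\qquad\Pp_1=\{X(X-a)\},\qquad\Pp_2=\{X^2-2-a\},$$
where $a\in\{\pm1,\pm\sqrt3\}$. Used alone, they give the sets $\{2,3\}$, $\{0,5\}$ and $\{0,1,4,5\}$, respectively.
\end{example}

\begin{example}
Let $n\geq4$ and $0\leq p\leq n/2$. Two hyperbolic $n$-manifolds can be isospectral in the degrees $p$ and $n-p$, and in no other, if and only if $p\neq1$
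and $n\neq2p+2$. In particular, in every even dimension $n\geq4$ there is a pair that is isospectral only in the middle degree.
\end{example}

\end{document}
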